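\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Add}{\mathsf{Add}}
\newcommand{\Rem}{\mathsf{Rem}}

\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Var}{Var}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}[section]

\title{Nearly perfect matchings in regular linear triple systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  A \emph{linear triple system} is a $3$-uniform hypergraph in which two
  edges share at most one vertex. Alon, Kim, and Spencer proved in 1997 that
  every $D$-regular linear triple system on $N$ vertices has a matching which
  misses $O(N D^{-1/2} \log^{3/2} D)$ vertices. They gave a similar bound
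  for larger edges, and asked whether their estimates are tight. The exponent
  was later improved for edges of size at least four, but not for triples.

  We show that some matching misses at most $N (\log D)^{O(1)}/D$ vertices,
  with no assumption relating $N$ and $D$. The exponent of $D$ is best
  possible. The proof replaces greedy steps by a search along alternating
  paths of logarithmic length, and controls that search by a second moment
  calculation over the ways in which two paths can intersect.
\end{abstract}

\maketitle

\section{Introduction}

Vizing's theorem~\cite{vizing} splits a $D$-regular simple graph on $N$
vertices into $D+1$ matchings, and so one of them misses at most $N/(D+1)$
vertices. This paper concerns the corresponding statement for triples. A
hypergraph is \emph{linear} (or \emph{simple}) if any two of its edges share
at most one vertex. How many vertices must a largest matching miss in a
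$D$-regular linear $3$-uniform hypergraph?

The answer can be as large as $N/D$. To see this, let $D$ be even, take three
copies of $\mathbb{Z}_D$, and let the edges be the triples $(x,y,z)$, with one
entry from each copy, such that $x+y=z$. Summing this equation over a perfect
matching would give $D/2 + D/2 \equiv D/2 \pmod D$, which is false. So every
matching misses at least $3$ of the $3D$ vertices. Disjoint unions give
examples with $N$ arbitrarily large.

General upper bounds come from the nibble method of R\"odl~\cite{rodl}. Frankl
and R\"odl~\cite{franklrodl} and Pippenger (see~\cite{pippenger}) used it to
find matchings which miss $o(N)$ vertices as $D \to \infty$. Alon, Kim, and
Spencer~\cite{aks} proved that in a $D$-regular linear $k$-uniform hypergraph,
the number of missed vertices can be brought down to
\[
  O\bigl(N D^{-1/2} \log^{3/2} D\bigr) \quad \text{if } k=3,
  \qquad
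  O\bigl(N D^{-1/(k-1)}\bigr) \quad \text{if } k>3,
\]
and they asked whether this is tight. Kostochka and R\"odl~\cite{kostochka}
and Vu~\cite{vu} extended such bounds to larger codegrees. The exponent
$1/(k-1)$ marks the point where a random greedy matching is expected to stop,
because the uncovered vertices no longer span edges. Kang, K\"uhn, Methuku,
and Osthus~\cite{kkmo} got past this point for every $k>3$, when $D$ is not
too small in terms of $N$. They increased the exponent by $\Theta(k^{-3})$ by
means of augmenting stars. Their result does not cover $k=3$, where to our
knowledge $1/2$ has remained the best exponent.

Much more is known for Latin squares and Steiner triple systems, in which $D$
is linear in $N$. Hatami and Shor~\cite{hatami} showed that $O(\log^2 N)$
missed vertices suffice for Latin squares. Keevash, Pokrovskiy, Sudakov, and
Yepremyan~\cite{kpsy} obtained $O(\log N/\log\log N)$ in both settings, and
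Montgomery~\cite{montgomery} obtained $O(1)$. Those arguments use the density
of the hypergraph.

We answer the question of Alon, Kim, and Spencer for triples, and find the
correct exponent. Logarithms are to base $2$.

\begin{theorem}
  \label{main-theorem}
  There is an absolute constant $C$ such that for every $D \ge 3$, every
  $D$-regular linear $3$-uniform hypergraph on $N$ vertices has a matching
  which misses at most $N (\log D)^C / D$ vertices.
\end{theorem}

\noindent \textbf{Remark.} Suppose that a partial Latin square of order $n$
uses each row, each column, and each symbol exactly $D$ times. By
Theorem~\ref{main-theorem}, it has a partial transversal with at least
$n - n(\log D)^C/D$ cells, however small $D$ is compared with $n$.

\medskip

Theorem~\ref{main-theorem} leaves a polylogarithmic gap to the example above,
and it does not improve on the dense results. The natural guess, for which we
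claim no credit, is that the example has the right order. We do not prove
this.

\begin{conjecture}
  Theorem~\ref{main-theorem} holds with $O(N/D)$ in place of
  $N(\log D)^C/D$.
\end{conjecture}

Our approach has parallels in the work of Lavrov and Loh~\cite{lavrovloh} on
increasing paths in random edge orderings. They beat the greedy algorithm by
exploring a tree of possible continuations before committing to one. They also
bounded the second moment of a family of long paths by sorting pairs of paths
into intersection profiles. Our proof has an analogue of each idea. If the uncovered
vertices have density $\rho$, then greedy steps need $D\rho^2$ to be large,
whereas a search of depth $\log D$ for augmenting paths only needs $D\rho$ to
be large. A sum over intersection profiles shows that the paths we select
rarely collide, and that their total effect has small variance. Augmenting
along alternating structures is an old idea, used for Latin squares
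in~\cite{bvw,woolbright,kpsy}, after the nibble in~\cite{kkmo}, and for random
assignment problems in~\cite{friezesorkin}. As in~\cite{aks}, we deliberately
waste some vertices to keep the process regular.

One more obstacle has to be overcome. Early in the process, the number of
uncovered vertices in a neighborhood fluctuates by about $\sqrt D$. If the
hypergraph expands poorly, these errors can persist, and they would swamp the
polylogarithmic number of uncovered vertices which should remain there at the
end. We cancel them by slightly changing the rates at which edges are
inserted. Linearity of the hypergraph shows that the cost of doing so is of
order $N/D$, up to logarithms.

Section~\ref{sec:reduction} reduces the theorem to a statement about one round
of a random process. Section~\ref{sec:algorithm} constructs the round, and
Section~\ref{sec:second} contains the second moment calculations.

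\section{Reduction to a single round}
\label{sec:reduction}

Let $H$ be a $D$-regular linear $3$-uniform hypergraph, identified with its
edge set. Its vertex set $V$ has size $N \ge 2D+1$. By increasing $C$, we may
assume that $D$ is large. Put
\[
  t = \lceil \log D \rceil, \qquad \kappa = t^{-3}, \qquad \delta = t^{-5},
  \qquad L = t^6, \qquad \gamma = t^{-13}.
\]
The constants in $O(\cdot)$ are absolute, and $X \lesssim Y$ means that
$X \le t^{O(1)} Y$. A norm without a subscript is Euclidean.

Each vertex $v$ has a set $\Gamma(v)$ of exactly $2D$ neighbors. Let $A$ be
the $V \times H$ incidence matrix, and let $B$ be the symmetric $V \times V$
matrix with $B_{uv} = \frac1{2D}$ for $u \in \Gamma(v)$, and zeros elsewhere.

\begin{lemma}
  \label{lem:K}
  There is an $H \times H$ matrix $K$ such that $AK = BA$, and the squares of
  the entries of $K$ sum to at most $\frac{N}{2D}$.
\end{lemma}

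\begin{proof}
  By linearity, $AA^{\mathsf T} = D(\mathrm{Id} + 2B)$. So $A$ has a singular
  value decomposition $\sum_i c_i \varphi_i \psi_i^{\mathsf T}$ in which the
  $\varphi_i$ are orthonormal eigenvectors of $B$, say
  $B\varphi_i = \omega_i \varphi_i$. Take
  $K = \sum_i \omega_i \psi_i \psi_i^{\mathsf T}$. Then $AK = BA$, and the
  sum of squares is
  $\sum_i \omega_i^2 \le \operatorname{tr} B^2 = \frac{N}{2D}$.
\end{proof}

A \emph{state} is a pair $(M,R)$, where $M \subseteq H$ is a matching and $R$
is a set of vertices not covered by $M$. The elements of $R$ are called
\emph{holes}. The other uncovered vertices form the \emph{waste} $Z$. For
$0 < \rho \le 1$, define
\[
  \beta = \beta(\rho) =
  \begin{cases}
    (3+4\kappa)\rho, & \text{if } \rho \ge 2\kappa, \\
    \bigl(3+\kappa - \frac{\kappa}{2t}\bigr)\rho, & \text{if } \rho < 2\kappa.
  \end{cases}
\]
In the following statement, $\rho$ is the intended density of the holes. The
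vector $y$ is a small change to the insertion rates, and $d$ is the
irregularity which this change fails to cancel.

\begin{prop}
  \label{prop:round}
  Let $(M,R)$ be a state with waste $Z$, let $t^{45}/D \le \rho \le 1$, and
  let $y \in \mathbb{R}^H$ satisfy $|y(e)| \le \delta\rho/D$ for all $e$. Put
  \[
    d = 2B(\one_R - \rho\one) + Ay, \qquad \cE = \|d\|_1 + N/D.
  \]
  Then there is a random state $(M',R')$, with waste $Z'$, such that:
  \begin{enumerate}
    \item[(i)] $\E[\one_{R'}] = (1-\gamma-\gamma\beta)\one_R
      + \gamma\bigl(\beta - (2+\kappa)\rho\bigr)\one$.
    \item[(ii)] $\Pr[e \in M' \setminus M] \le (|e \cap R| + \rho)/D$ for
      every $e \in H$.
    \item[(iii)] $\E|Z'| - |Z| \lesssim \cE$.
    \item[(iv)] $\one_{R'} - \E[\one_{R'}] = A\xi + s$, where
      $\xi \in \mathbb{R}^H$ and $s \in \mathbb{R}^V$ are random vectors with
      mean zero, and for every $g \in \mathbb{R}^H$,
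      \[
        \E \langle g, \xi \rangle^2 \lesssim
        \sum_{e \in H} g(e)^2
        \left( \frac{|e \cap R| + \rho}{D} + \rho \one_M(e) \right),
        \qquad
        \E \|Bs\|^2 \lesssim \frac{|Z| + \cE}{D}.
      \]
  \end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main-theorem}]
  Put $\rho_0 = 1$, and define
  \[
    \lambda_n = 1 - \gamma - \gamma\beta(\rho_n), \qquad
    \rho_{n+1} = \lambda_n \rho_n
    + \gamma\bigl(\beta(\rho_n) - (2+\kappa)\rho_n\bigr).
  \]
  Then $\frac12 \le \lambda_n \le 1$ and $\rho_{n+1} \ge \lambda_n\rho_n$.
  In both cases of the definition of $\beta$,
  \[
    \rho_{n+1} - \rho_n
    = \gamma\bigl(\beta(\rho_n)(1-\rho_n) - (3+\kappa)\rho_n\bigr)
    \le -\frac{\gamma\kappa}{2t}\rho_n.
  \]
  So the first index $n^*$ with $\rho_{n^*} < t^{45}/D$ satisfies
  $n^* \lesssim 1$.

  Start from $(M_0,R_0) = (\emptyset,V)$. For each $n < n^*$, apply
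  Proposition~\ref{prop:round} to $(M_n,R_n)$ with $\rho_n$ and a vector $y_n$
  chosen below. Write $d_n, \cE_n, \xi_n, s_n$ for the resulting quantities,
  and let $r_n = \one_{R_n} - \rho_n\one$. By (i) and (iv),
  $r_{n+1} = \lambda_n r_n + A\xi_n + s_n$, where $\xi_n$ and $s_n$ are
  martingale differences. Since $r_0=0$, we have $r_n = AW_n + S_n$, where
  \[
    W_n = \sum_{k<n} \Lambda_{k,n} \xi_k, \qquad
    S_n = \sum_{k<n} \Lambda_{k,n} s_k, \qquad
    \Lambda_{k,n} = \lambda_{k+1} \cdots \lambda_{n-1}.
  \]
  Put $y_n^0 = -2KW_n$. We obtain $y_n$ from $y_n^0$ by replacing with zero
  every entry whose absolute value exceeds $\delta\rho_n/D$. This choice
  depends only on the earlier rounds, and Lemma~\ref{lem:K} gives
  \begin{equation}
    \label{eq:dn}
    d_n = 2Br_n + Ay_n = A(y_n - y_n^0) + 2BS_n.
  \end{equation}

  Since $\E[r_k] = 0$, each vertex lies in $R_k$ with probability $\rho_k$.
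  So (ii) gives $\Pr[e \in M_k] \le 4n^*/D$, and (iv) gives
  $\E\langle g,\xi_k\rangle^2 \lesssim \rho_k\|g\|^2/D$ for each fixed $g$.
  Also $\Lambda_{k,n} \le \min\{1, \rho_n/\rho_{k+1}\}$, so that
  $\Lambda_{k,n}^2\rho_k \le 2\rho_n$. Martingale differences are orthogonal,
  and hence $\E\langle g, W_n\rangle^2 \lesssim \rho_n\|g\|^2/D$. Applying
  this to each row of $K$, we find that
  $\E\|y_n^0\|^2 \lesssim \rho_n N/D^2$. Therefore
  \begin{equation}
    \label{eq:truncation}
    \E\|A(y_n - y_n^0)\|_1 \le 3\E\|y_n - y_n^0\|_1
    \le \frac{3D}{\delta\rho_n} \E\|y_n^0\|^2 \lesssim \frac ND.
  \end{equation}

  Let $x = \max_{n<n^*} \E[\cE_n]$. By (iii), $\E|Z_n| \lesssim x$ for all
  $n \le n^*$. By (iv) and orthogonality, $\E\|BS_n\|^2 \lesssim x/D$, and so
  $\E\|BS_n\|_1 \lesssim \sqrt{Nx/D}$ by Cauchy--Schwarz. Together with
  \eqref{eq:dn} and \eqref{eq:truncation}, this yields
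  \[
    x \lesssim \frac ND + \sqrt{\frac{Nx}{D}},
  \]
  and thus $x \lesssim N/D$. The expected number of vertices missed by
  $M_{n^*}$ is then $\rho_{n^*}N + \E|Z_{n^*}| \lesssim N/D$, and some outcome
  does at least this well.
\end{proof}

\section{The look-ahead algorithm}
\label{sec:algorithm}

For the rest of the paper, fix $M, R, \rho, y$ as in
Proposition~\ref{prop:round}, and put
\[
  p = \gamma\rho, \qquad \Delta = 2D\rho.
\]
Thus $Dp \ge t^{32}$ and $\Delta \ge t^{45}$.

Split $Z$ arbitrarily into triples and at most one smaller set. These sets and
the edges of $M$ are the \emph{blocks}. A block is \emph{full} if it has three
vertices, and \emph{short} otherwise. The blocks and the singletons $\{u\}$
with $u \in R$ partition $V$. We call all of these sets \emph{cells}, and write
$[v]$ for the cell containing $v$.

The round will add a set $\Add \subseteq H$ of disjoint edges, and remove a
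set $\Rem$ of blocks which includes every block meeting an added edge. The
provisional set of new holes is then
\[
  X = \bigl(R \cup V(\Rem)\bigr) \setminus V(\Add),
\]
where $V(\cdot)$ denotes the union of a family of sets.

\subsection{Intuitive calculation}

This subsection is only motivation. Suppose that the holes are evenly spread,
and that each hole inserts each of its $D$ edges at rate $1/D$. Every covered
vertex is then hit at rate about $2\rho$, and every block at rate $6\rho$. If
each hit forced a removal, we would create holes much faster than we fill
them.

So we string the inserted edges into long \emph{chains}, in which consecutive
edges hit different vertices of the same block. Almost every removal now pays
for two hits, and the removal rate drops to about $3\rho$. For small $\rho$,
this nearly breaks even. Each old hole is traded for the third vertex of a
removed block, and these new holes are freshly random.

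To make a profit, we look for alternating paths through the new holes which
add $t$ edges and remove only $t-1$ blocks. New holes have density about $p$.
The search tree from one of them has about $(4Dp)^t$ leaves, and a proportion
$p$ of the leaves are successful. Successes are therefore plentiful as soon as
$Dp$ is large. Such paths supply the saving $\frac{\kappa}{2t}$ in the
definition of $\beta$.

\subsection{Chains}

An \emph{arc} is an ordered triple $(b,u,a)$ with $\{b,u,a\} \in H$ and
$u \in R$. It \emph{starts} at $b$ and \emph{ends} at $a$. The number of arcs
starting at $v$ is
\[
  \deg(v) = |\Gamma(v) \cap R| = \Delta + D\,(d - Ay)(v),
\]
so $|\deg(v) - \Delta| \le \frac12\delta\Delta + D|d(v)|$. Call $v$
\emph{heavy} if $\deg(v) > (1+\delta)\Delta$. In that case
$\deg(v) \le 4D|d(v)|/\delta$.

We discard all arcs which start or end at a heavy vertex. There are at most
$8D\|d\|_1/\delta$ of these, and from now on ``arc'' means a remaining arc.
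Let $\deg'(v) \le (1+\delta)\Delta$ be the number of arcs starting at $v$,
which is also the number ending at $v$. Put
\[
  \phi(v) = \max\{0,\ 1 - \delta - \deg'(v)/\Delta\}, \qquad
  \phi(f) = \sum_{v \in f}\phi(v) \quad \text{for a block } f.
\]
Since $\Delta\phi(v) \le D|d(v)| + \deg(v) - \deg'(v)$, we have
\begin{equation}
  \label{eq:irregular}
  \rho\sum_v \phi(v) \lesssim \cE, \qquad
  \rho \cdot |\{v : v \text{ is heavy}\}| \lesssim \cE.
\end{equation}

Let $k(e) \le 2|e \cap R|$ be the number of arcs on the edge $e$. Our target
rate for adding $e$ is
\[
  \alpha(e) = \frac{k(e)}{2D} + \frac{\kappa\rho}{D} + y(e),
  \qquad \text{so that} \quad
  0 < \alpha(e) \le \frac{|e \cap R| + \rho}{D}.
\]
Counting the arcs which contain $v$ in each of the three positions gives
\begin{equation}
  \label{eq:load}
  A\alpha(v) \le \one_R(v) + (2 + \kappa + 3\delta)\rho.
\end{equation}
Had no arcs been discarded, $A\alpha$ would equal
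$\one_R + 2B\one_R + \kappa\rho\one + Ay = \one_R + (2+\kappa)\rho\one + d$.
Hence
\begin{equation}
  \label{eq:load-error}
  \|A\alpha - \one_R - (2+\kappa)\rho\one\|_1 \lesssim \cE.
\end{equation}

An ordered pair of distinct vertices in one full block is a \emph{link}.
Consider sequences $S$ of arcs $(b_1,u_1,a_1), \dots, (b_\ell,u_\ell,a_\ell)$,
with $\ell \ge 1$, in which every $(a_i,b_{i+1})$ is a link. Give $S$ the
weight
\[
  \nu(S) = \eta(b_1)\, q^{\ell-1}\, \eta(a_\ell),
  \qquad \text{where} \quad
  q = \frac1{2(1+3\delta)\Delta}, \quad
  \eta(a) = 1 - q\sum_{b :\, (a,b) \text{ is a link}} \deg'(b).
\]
Note that $\eta(a) \ge \delta$. These weights describe a random walk on arcs
which takes each available next arc with probability $q$, and otherwise stops.
Running this walk independently in both directions shows that the total weight
of all occurrences of a given arc is $1$. Likewise, the total weight of all
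occurrences of a given linked pair of consecutive arcs is $q$.

We call $S$ a \emph{chain} if $\ell \le L$ and the $2\ell+1$ cells
\[
  [b_1],\ [u_1],\ [a_1],\ [u_2],\ [a_2],\ \dots,\ [u_\ell],\ [a_\ell]
\]
are distinct. They form the \emph{footprint} of $S$. To \emph{execute} $S$, add
its $\ell$ edges, and remove the blocks in its footprint. For each $i<\ell$,
this \emph{releases} the vertex of $[a_i]$ other than $a_i$ and $b_{i+1}$.

Each chain will be proposed with probability $P_S = \gamma\nu(S)/(2D)$. Let
$\mu(c)$ be the sum of $P_S$ over the chains which release the vertex $c$.

\begin{lemma}
  \label{lem:chains}
  Let $\{a,b,c\}$ be a full block. Then
  \[
    p\bigl(1 - 6\delta - \phi(a) - \phi(b)\bigr) \le \mu(c) \le p.
  \]
  For each cell $x \ne [c]$, the chains which release $c$ and have $x$ in
  their footprint contribute $O(pL/\Delta)$ to $\mu(c)$.
\end{lemma}

\begin{proof}
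  Consider all sequences with a marked occurrence of the link $(a,b)$ or
  $(b,a)$. Their total weight is $2q\deg'(a)\deg'(b) \le \Delta$, and it is at
  least $\Delta(1 - 5\delta - \phi(a) - \phi(b))$. Since
  $\gamma/(2D) = p/\Delta$, the bounds on $\mu(c)$ follow if the sequences
  which are not chains have weight at most $\delta\Delta$.

  Generate the arcs one at a time, outwards from the mark. Those sequences
  with more than $L/2$ arcs on one side have weight at most
  $2\Delta(1-\delta)^{\lfloor L/2 \rfloor} = o(\delta\Delta)$. By linearity,
  only $O(1)$ arcs at a given vertex have one of their other two vertices in a
  given cell. So the sequences in which a specified arc enters a specified
  cell have weight $O(1)$, even if that cell depends on the arcs generated
  earlier. Indeed, the weight is $O(q\Delta)$ for an arc next to the mark, and
  at most $\Delta \cdot O(q)$ for a later arc. Thus the sequences of length at
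  most $L$ which repeat a cell have weight $O(L^2) = o(\delta\Delta)$. In the
  same way, those which meet $x$ have weight $O(L)$, which proves the last
  claim.
\end{proof}

\subsection{Routes and bundles}

The objects in this subsection are used only when $\rho < 2\kappa$.

A \emph{route} is a sequence $(b_1,u_1,a_1), \dots, (b_t,u_t,a_t)$ of ordered
edges of $H$ in which every $(a_i,b_{i+1})$ is a link. Here $u_i$ need not be a
hole. The $t+2$ vertices $b_1, u_1, \dots, u_t, a_t$ are its \emph{terminals},
and $[a_1], \dots, [a_{t-1}]$ are its \emph{link blocks}.

A \emph{bundle} is a route together with $t+2$ chains, one releasing each
terminal. We require the chains to have disjoint footprints, and the link
blocks to be distinct and outside these footprints. The footprint of the bundle
consists of its link blocks, and of a formal symbol $\hat v$ for each terminal
$v$. To execute the bundle, add the $t$ edges of the route and remove the link
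blocks. We will do so only when its chains are executed as well.

We count routes by means of the following \emph{reference walk}. Choose $b_1$
uniformly from $V$. Given $b_i$, choose $(b_i,u_i,a_i)$ uniformly from the $2D$
ordered edges starting at $b_i$. If $[a_i]$ is a full block, choose $b_{i+1}$
uniformly from $[a_i] \setminus \{a_i\}$, and otherwise put $b_{i+1} = a_i$.
This walk has the same distribution as its reversal. Each of its $t$ steps is a
uniformly random ordered edge, and each of its $3t$ positions is a uniformly
random vertex. It equals any given route with probability
$\varpi = 1/(N(2D)^t 2^{t-1})$.

Each bundle $I$ receives the probability
\[
  P_I = \frac{\kappa' p N \varpi}{p^{t+2}} = \frac{2\kappa'}{p(4Dp)^t},
  \qquad \text{where} \quad \kappa' = \frac{\kappa-\delta}{3t}.
\]
This is at most $1$ because $p \ge 1/D$ and $4^t \ge D^2$.

\subsection{Algorithm look-ahead}

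We need two more operations. The \emph{insertion} of $e \in H$ adds $e$ and
removes the blocks meeting $e$. Its footprint is the set of cells meeting $e$,
and its probability is $P_I = 2\gamma\alpha(e)$. The \emph{deletion} of a block
$f$ just removes $f$. Its footprint is $\{f\}$, and its probability is
$P_I = 2\gamma\beta$.

Chains, bundles, insertions, and deletions are all called \emph{items}. The
\emph{support} $\sigma(I)$ of an item consists of $I$ itself and, if $I$ is a
bundle, its $t+2$ chains. Two distinct items \emph{clash} if their footprints
intersect.

\begin{enumerate}
  \item For each item $I$, independently set $x_I = 1$ with probability $P_I$,
    and $x_I = 0$ otherwise. Call $I$ \emph{proposed} if $x_J = 1$ for all
    $J \in \sigma(I)$.

  \item Call a proposed item $I$ \emph{clear} if no member of $\sigma(I)$
    clashes with a proposed item. Execute every clear chain and every clear
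    bundle.

  \item Execute each clear insertion if a further independent coin shows
    heads. Fix the biases in advance so that
    $\Pr[e \in \Add] = \gamma\alpha(e)$ for all $e$.

  \item Let $\chi(f)$ be the probability that the block $f$ is removed in
    Steps (2) and (3). Execute each clear deletion if a further independent
    coin shows heads. Fix the biases in advance so that
    $\Pr[f \in \Rem] = \max\{\chi(f), \gamma\beta\}$ for all $f$.

  \item Let $\pi(v) = \Pr[v \in X]$, and let $\pi^*(v)$ be the value
    prescribed for $\Pr[v \in R']$ in Proposition~\ref{prop:round}(i). Obtain
    $R'$ from $X$ by treating the vertices independently, as follows.
    \begin{enumerate}
      \item If $\pi(v) \ge \pi^*(v)$, force $v \notin R'$ with probability
        $\theta_v = (\pi(v) - \pi^*(v))/\pi(v)$.
      \item If $\pi(v) < \pi^*(v)$, force $v \in R'$ with probability
        $\theta_v = (\pi^*(v) - \pi(v))/(1 - \pi(v))$.
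    \end{enumerate}
    Let $M'$ consist of the edges of $(M \setminus \Rem) \cup \Add$ which
    avoid $R'$.
\end{enumerate}

Clear items have disjoint footprints, and the chains of a clear bundle are
clear. It follows that the added edges are disjoint, that each block is removed
at most once, and that every block meeting an added edge is removed. So
$(M',R')$ is a state. For later use, note that
\begin{equation}
  \label{eq:target}
  \tfrac12 p \le \pi^*(v) \le 2p \quad \text{if } v \notin R, \qquad
  \gamma \le 1 - \pi^*(v) \le 4\gamma \quad \text{if } v \in R.
\end{equation}

\subsection{Managing clashes}

We must check that the biases in Steps (3) and (4) exist. The expected number
of proposed chains which contain the edge $e$ is at most $\gamma k(e)/(2D)$.
Since $\mu \le p$, the expected number of proposed bundles on any one route is
at most $\kappa' pN\varpi$. So the expected number whose route contains $e$ is
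at most
\[
  \kappa' pN \cdot t \cdot \frac{6}{2DN} = \frac{(\kappa-\delta)p}{D}.
\]
These two bounds add up to at most $\gamma\alpha(e)$. Including insertions, we
obtain
\begin{equation}
  \label{eq:edge-rate}
  \E\bigl[\text{number of proposed items which would add } e\bigr]
  \le 3\gamma\alpha(e).
\end{equation}
Let $\tau(v)$ be the expected number of proposed items which would either add
an edge containing $v$, or remove a block containing $v$. Apart from deletions,
an item only removes blocks which meet the edges it adds. So \eqref{eq:load}
and \eqref{eq:edge-rate} give
\begin{equation}
  \label{eq:vertex-rate}
  \tau(v) = O(p) \quad \text{if } v \notin R, \qquad
  \tau(v) = O(\gamma) \quad \text{if } v \in R.
\end{equation}

Bundles can share chains, and so we also need estimates which hold under
conditioning. The next lemma is proved in Section~\ref{sec:profiles}, using
only Step (1) of the algorithm.

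\begin{lemma}
  \label{lem:overlap}
  Let $\cJ$ be a set of at most $t^2$ items, and let $m(v)$ be the number of
  chains in $\cJ$ which release $v$. Condition on $x_J = 1$ for all
  $J \in \cJ$.
  \begin{enumerate}
    \item[(a)] For each cell, the expected number of proposed items outside
      $\cJ$ with that cell in their footprint is $O(\gamma)$.
    \item[(b)] For each vertex $v$, the expected number of proposed bundles
      outside $\cJ$ with $v$ as a terminal is at most
      $\kappa m(v) + O(\gamma)$.
  \end{enumerate}
\end{lemma}

Take $\cJ = \sigma(I)$. Its members do not clash with each other, and
$m \le 1$. Their footprints contain $O(L)$ cells if $I$ is not a bundle. If $I$
is a bundle, they contain $O(tL)$ cells and $t+2$ symbols. Hence
\begin{equation}
  \label{eq:clear}
  \Pr[I \text{ is clear} \mid I \text{ is proposed}] \ge
  \begin{cases}
    1 - O(t^{-2}), & \text{if $I$ is a bundle}, \\
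    1 - \delta, & \text{otherwise}.
  \end{cases}
\end{equation}
In particular, the insertion of $e$ is clear with probability at least
$\gamma\alpha(e)$, while Step (2) adds $e$ with probability at most
$\gamma\alpha(e)$. Each deletion is clear with probability at least
$\gamma\beta$. Since no edge is added twice and no block is removed twice, the
required biases exist.

\subsection{Rigorous analysis}

We now show that the removals forced by our added edges almost fit within the
budget $\gamma\beta$.

\begin{lemma}
  \label{lem:budget}
  We have $\sum_f \max\{0,\ \chi(f) - \gamma\beta\} \lesssim \cE$, where the
  sum is over all blocks.
\end{lemma}

\begin{proof}
  The short block, if there is one, contributes $O(p) = O(\cE)$ by
  \eqref{eq:vertex-rate}. Let $f$ be a full block, and let
  $Y = |f \cap V(\Add)|$. By Step (3) and \eqref{eq:load},
  $\E[Y] \le p(6 + 3\kappa + 9\delta)$. Also
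  \[
    \chi(f) = \Pr[Y \ge 1] = \E[Y] - \E[\max\{0, Y-1\}].
  \]
  There are three ways to earn one unit of $\max\{0,Y-1\}$: an executed chain
  releases a vertex of $f$; such a vertex is a terminal of an executed bundle;
  or $f$ is a link block of an executed bundle. By Lemma~\ref{lem:chains} and
  \eqref{eq:clear}, the first has probability at least
  $p(3 - 21\delta - 2\phi(f))$. Writing $\zeta(f)$ for the sum of the
  probabilities of the other two, we get
  \begin{equation}
    \label{eq:budget}
    \chi(f) \le p(3 + 3\kappa + 30\delta) + 2p\,\phi(f) - \zeta(f).
  \end{equation}
  If $\rho \ge 2\kappa$, then the first term is at most $\gamma\beta$, and we
  are done by \eqref{eq:irregular}.

  Suppose now that $\rho < 2\kappa$. We need a lower bound on $\zeta(f)$. For
  a route, let $\Phi$ be $p^{-(t+2)}$ times the sum, over all bundles on that
  route, of the product of $P_S$ over the bundle's chains. Put $\Phi = 0$ for
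  an outcome of the reference walk which is not a route. Call a position
  \emph{special} if it is one of the $t+2$ terminals or one of
  $a_1, \dots, a_{t-1}$. By \eqref{eq:clear} and the choice of $P_I$,
  \begin{equation}
    \label{eq:zeta}
    \zeta(f) \ge \bigl(1 - O(t^{-2})\bigr)\, \kappa' p
    \sum_{v \in f}\ \sum_{i \text{ special}}
    \E[\Phi \mid \text{position $i$ is $v$}],
  \end{equation}
  where the expectation refers to the reference walk.

  To measure irregularity at a vertex $x$, let $h(x)$ be the sum of three
  terms:
  \begin{itemize}
    \item $1$, if $x$ is heavy or lies in the short block;
    \item $\phi([x])$, if $x$ is not a hole;
    \item the proportion of edges through $x$ whose other two vertices lie in
      one block.
  \end{itemize}
  At most $N$ pairs of vertices lie within blocks, and each lies in at most
  one edge. So the third terms sum to at most $N/D$, and \eqref{eq:irregular}
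  gives $\rho\sum_x h(x) \lesssim \cE$. Let $h^*$ be the sum of $h$ over the
  $3t$ positions of the walk.

  Call the walk \emph{tidy} if all its vertices lie in full blocks, and no two
  positions lie in the same block except for the pairs $a_j, b_{j+1}$.
  Consider a tidy walk, and choose a chain releasing each terminal. By the
  last part of Lemma~\ref{lem:chains}, the choices in which two chains share a
  cell, or a chain meets a link block, have total weight
  $O(t^2L^2/\Delta)\,p^{t+2}$. (If two chains share a cell, then for at least
  one of them it is not the block of its own terminal.) The first part of
  Lemma~\ref{lem:chains} now gives
  \[
    \Phi \ge \prod_{\text{terminals } c} \frac{\mu(c)}{p}
    - O\Bigl(\frac{t^2L^2}{\Delta}\Bigr)
    \ge 1 - O(t\delta) - h^*.
  \]

  Next, condition on position $i$ being $v$, and generate the walk outwards
  from there. Each edge is chosen uniformly from the $D$ edges through an
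  already generated vertex $x$. One of its two new vertices is a hole with
  probability at most $\deg(x)/D$, which is at most $3\rho$ unless $x$ is
  heavy. One of them lies in a block already visited with probability
  $O(t/D)$. The chance that they share a block is the third term of $h(x)$,
  and any visit to the short block is counted by $h^*$. As $t\rho = O(t^{-2})$,
  the walk fails to be tidy with conditional probability at most
  $O(t^{-2}) + 2\E[h^* \mid \text{position $i$ is $v$}]$. Therefore
  \[
    \E[\Phi \mid \text{position $i$ is $v$}]
    \ge 1 - O(t^{-2}) - 3\E[h^* \mid \text{position $i$ is $v$}].
  \]

  There are $2t+1$ special positions, and
  $3(2t+1)\kappa' = (\kappa-\delta)(2 + \frac1t)$. Since
  $\kappa t^{-2} = \delta$, the bound \eqref{eq:zeta} becomes
  \[
    \zeta(f) \ge p\Bigl(2\kappa + \frac\kappa t - O(\delta)\Bigr)
    - \varepsilon(f),
    \qquad
    \varepsilon(f) = 3p \sum_{v \in f}\ \sum_{i \text{ special}}
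    \E[h^* \mid \text{position $i$ is $v$}].
  \]
  Every position is uniformly distributed, so
  $\sum_f \varepsilon(f) = O(t^2)\, p\sum_x h(x) \lesssim \cE$. Finally,
  $\delta = o(\kappa/t)$, and so \eqref{eq:budget} gives
  \[
    \chi(f) \le p\Bigl(3 + \kappa - \frac\kappa t + O(\delta)\Bigr)
    + 2p\,\phi(f) + \varepsilon(f)
    \le \gamma\beta + 2p\,\phi(f) + \varepsilon(f).
  \]
  Summing over $f$ and using \eqref{eq:irregular} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:round}(i)--(iii)]
  Step (5) makes $\Pr[v \in R'] = \pi^*(v)$, which is (i). Step (3) gives
  (ii). For (iii), compare
  \begin{align*}
    \pi(v) &= \one_R(v) + (1 - \one_R(v))\Pr\bigl[[v] \in \Rem\bigr]
    - \gamma A\alpha(v), \\
    \pi^*(v) &= \one_R(v) + (1 - \one_R(v))\gamma\beta
    - \gamma\bigl(\one_R(v) + (2+\kappa)\rho\bigr).
  \end{align*}
  By Lemma~\ref{lem:budget} and \eqref{eq:load-error},
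  \begin{equation}
    \label{eq:reset}
    \|\pi - \pi^*\|_1 \lesssim \cE.
  \end{equation}
  Steps (2)--(4) create no waste. In Step (5), the vertex $v$ changes status
  with probability $|\pi(v) - \pi^*(v)|$, and each change creates at most two
  waste vertices. This proves (iii).
\end{proof}

\section{Computing the second moment of a round}
\label{sec:second}

It remains to prove Lemma~\ref{lem:overlap} and
Proposition~\ref{prop:round}(iv). The second of these will follow from the
next lemma, which says that the items behave, up to logarithmic factors, as
though they were independent.

\begin{lemma}
  \label{lem:variance}
  For any real coefficients $c_I$,
  \[
    \Var\Bigl[\sum_I c_I \one\{I \text{ is executed}\}\Bigr]
    \lesssim \sum_I c_I^2 \Pr[I \text{ is proposed}].
  \]
\end{lemma}

\subsection{Intersection profiles}
\label{sec:profiles}

Much as in~\cite{lavrovloh}, we group paths according to how they meet a given
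structure. The \emph{profile} of a bundle is the set $Q$ of terminal positions
whose chains belong to $\cJ$. We first bound the chance that the reference
walk takes prescribed values on a profile.

\begin{lemma}
  \label{lem:walk}
  Prescribe vertices at $j$ of the terminal positions of the reference walk.
  If $1 \le j \le t+1$, then the walk takes these values with probability at
  most $N^{-1}(2D)^{1-j}$. If $j = t+2$, the probability is at most
  $N^{-1}(2D)^{-t}$. If instead we prescribe one terminal and one of
  $a_1, \dots, a_{t-1}$, the probability is at most $1/(2DN)$.
\end{lemma}

\begin{proof}
  Given $b_i$ and the earlier steps, each of $u_i$ and $a_i$ is uniform on
  $\Gamma(b_i)$. Also, given $u_i$, the vertex $a_i$ is uniform on
  $\Gamma(u_i)$. This proves the last claim. It proves the first claim when
  $a_t$ is not prescribed, since the first constraint costs $1/N$ and each
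  later one costs at most $1/(2D)$. By reversal, it also covers the case where
  $b_1$ is not prescribed.

  If both ends are prescribed and $j \le t+1$, then some $u_i$ is free. By
  reversibility, we may compute the probability by running the walk forwards
  from $b_1$ to $b_i$, running it backwards from $a_t$ to $a_i$, and
  multiplying by $N^{-1}B_{b_ia_i} \le 1/(2DN)$. Each of the other $j-2$
  constraints costs at most $1/(2D)$, as required. For $j = t+2$, ignore one
  constraint.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:overlap}]
  Items other than bundles are proposed independently of each other, and they
  contribute $O(\gamma)$ to (a) by \eqref{eq:vertex-rate}. So we need only
  consider bundles.

  We have $\sum_v m(v) \le t^2L = t^8$. Under the conditioning, the chains
  releasing $v$ have total probability at most $p + m(v)$. Hence the expected
  number of proposed bundles outside $\cJ$, on a route whose terminal in
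  position $i$ is $v_i$, is at most
  \[
    \kappa' pN\varpi \prod_i \Bigl(1 + \frac{m(v_i)}{p}\Bigr)
    = \kappa' pN\varpi \sum_Q \prod_{i \in Q} \frac{m(v_i)}{p}.
  \]
  We sum over routes, and split the result according to $|Q|$.

  For $|Q| \ge 2$, we ignore the extra condition imposed in (a) or (b). By
  Lemma~\ref{lem:walk} and $Dp \ge t^{32}$, the profiles with
  $2 \le |Q| \le t+1$ contribute at most
  \[
    \kappa' \sum_{j=2}^{t+1} \binom{t+2}{j}\, t^{8j}\, (2Dp)^{1-j}
    = O\Bigl(\frac{t^{18}}{Dp}\Bigr) = O(\gamma).
  \]
  The profile with $|Q| = t+2$ contributes at most
  \[
    \kappa' p \Bigl(\frac{t^8}{p}\Bigr)^{t+2} (2D)^{-t}
    \le \frac{t^{16}}{p} \Bigl(\frac{t^8}{2Dp}\Bigr)^t
    \le t^{16} D\, 4^{-t} = O(\gamma).
  \]
  This term is small because the search has depth $t \ge \log D$.

  For $|Q| \le 1$, we use the extra condition. In (a), it places one of
  $a_1, \dots, a_{t-1}$ in a given cell, and in (b), it places $v$ at one of
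  the terminal positions. The empty profile contributes
  $O(t\kappa' p) = O(\gamma)$. If $Q = \{i\}$ and the extra condition concerns
  a position other than $i$, then Lemma~\ref{lem:walk} bounds the total over
  all such choices by $O(t^2 \cdot t^8/D) = O(\gamma)$. The only remaining case
  arises in (b), when $Q = \{i\}$ and $v_i = v$. It contributes at most
  $(t+2)\kappa' m(v) \le \kappa m(v)$.
\end{proof}

\subsection{Estimating the variance}

We use the Efron--Stein inequality~\cite{efronstein,steele} in the following
form. Let $F$ be a function of finitely many independent $\{0,1\}$-valued
variables $x_J$, and let $F^J$ be its value after $x_J$ is set to $0$. Then
\[
  \Var[F] \le \E\Bigl[\sum_{J :\, x_J = 1} (F - F^J)^2\Bigr].
\]

\begin{proof}[Proof of Lemma~\ref{lem:variance}]
  First condition on the coins of Steps (3) and (4). The conditional mean of
  our sum is a linear function of these independent coins, and its variance is
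  at most $\sum_I c_I^2 \Pr[I \text{ is clear}]^2$. Given the coins, the sum
  has the form $F = \sum_I c_I \one\{I \text{ is clear}\}$, with some
  coefficients replaced by zero. So it is enough to prove the bound for $F$.

  Fix an outcome and an item $J$ with $x_J = 1$. Let $n_J$ be the number of
  proposed items with $J$ in their support. Let $C_J$ be the set of items
  which become clear, or stop being clear, when $x_J$ is set to $0$. We claim
  that $|C_J| = O(L^2)\,n_J$.

  Every $I \in C_J$ is proposed, and at most $n_J$ of them have
  $J \in \sigma(I)$. Any other $I \in C_J$ is clear after the change, and some
  member of its support clashes with one of the $n_J$ items. After the change,
  the clear items have disjoint footprints. So each of the $n_J$ items clashes
  with at most $2L+1$ of them, and each of those lies in the support of at most
  $L$ clear items. This proves the claim.

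  By the Efron--Stein and Cauchy--Schwarz inequalities,
  \[
    \Var[F] \le O(L^2) \sum_I c_I^2\,
    \E\Bigl[\sum_{J :\, I \in C_J} n_J\Bigr].
  \]
  The inner sum vanishes unless $I$ is proposed. It is at most the number of
  triples $(I',J,I'')$ such that $I'$ and $I''$ are proposed,
  $J \in \sigma(I') \cap \sigma(I'')$, and $I'$ either equals $I$ or clashes
  with a member of $\sigma(I)$.

  Given that $I$ is proposed, the expected number of choices for $I'$ is
  $O(1)$, by Lemma~\ref{lem:overlap} with $\cJ = \sigma(I)$. Now fix $I'$,
  condition on both $I$ and $I'$ being proposed, and let
  $\cJ = \sigma(I) \cup \sigma(I')$. There are at most $t+3$ choices for $J$.
  Either $I'' \in \cJ$, or $I''$ is a bundle with a terminal among the at most
  $L$ vertices released by $J$. By Lemma~\ref{lem:overlap}(b), the expected
  number of choices for $(J,I'')$ is $t^{O(1)}$. So the expectation in the
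  last display is at most $t^{O(1)}\Pr[I \text{ is proposed}]$.
\end{proof}

\subsection{Completing the round}

\begin{proof}[Proof of Proposition~\ref{prop:round}(iv)]
  Let $Z^- = Z \cap V(\Rem)$. We have
  \[
    \one_{R'} = \one_R + A\bigl(\one_{\Rem \cap M} - \one_{\Add}\bigr)
    + \one_{Z^-} + (\one_{R'} - \one_X).
  \]
  Let $\xi$ be the centered version of $\one_{\Rem \cap M} - \one_{\Add}$, and
  let $s$ be the centered version of $\one_{Z^-} + \one_{R'} - \one_X$.

  Each item adds and removes $O(L)$ edges and blocks. So if we write
  $\langle g, \one_{\Rem \cap M} - \one_{\Add}\rangle$ as a sum over executed
  items, then $c_I^2$ is at most $O(L)$ times the sum of $g(e)^2$ over the
  edges added or removed by $I$. Lemma~\ref{lem:variance}, with
  \eqref{eq:edge-rate} and \eqref{eq:vertex-rate}, gives
  \[
    \E\langle g,\xi\rangle^2
    \lesssim \sum_e g(e)^2 \bigl(\alpha(e) + \rho\one_M(e)\bigr),
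  \]
  which is the first bound in (iv). The same argument shows that for every
  $z \in \mathbb{R}^V$,
  \begin{equation}
    \label{eq:vertex-variance}
    \Var\langle z, \one_X\rangle \lesssim \sum_v z(v)^2\tau(v), \qquad
    \Var\langle z, \one_{Z^-}\rangle \lesssim \sum_{v \in Z} z(v)^2.
  \end{equation}

  Finally, consider $G = \langle z, \one_{R'} - \one_X\rangle$. Given $X$, the
  changes in Step (5) are independent, and so
  \[
    \E\bigl[\Var[G \mid X]\bigr] \le \sum_v z(v)^2\, |\pi(v) - \pi^*(v)|.
  \]
  Up to an additive constant, $\E[G \mid X]$ equals
  $-\sum_v \theta_v z(v)\one_X(v)$. By \eqref{eq:vertex-variance}, its variance
  is $\lesssim \sum_v z(v)^2\theta_v^2\tau(v)$. In both cases of Step (5),
  \[
    \theta_v \le
    \frac{|\pi(v) - \pi^*(v)|}{\min\{\pi^*(v),\, 1 - \pi^*(v)\}}.
  \]
  By \eqref{eq:target} and \eqref{eq:vertex-rate}, $\tau(v)$ is at most a
  constant times this denominator. As $\theta_v \le 1$, it follows that
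  $\theta_v^2\tau(v) = O(|\pi(v) - \pi^*(v)|)$. Altogether,
  \[
    \E\langle z,s\rangle^2
    \lesssim \sum_v z(v)^2\bigl(\one_Z(v) + |\pi(v) - \pi^*(v)|\bigr).
  \]
  We sum this as $z$ runs over the rows of $B$. The squares of the entries in
  each column of $B$ add up to $\frac1{2D}$, and so \eqref{eq:reset} gives
  $\E\|Bs\|^2 \lesssim (|Z| + \cE)/D$. This establishes
  Proposition~\ref{prop:round}, and with it Theorem~\ref{main-theorem}.
\end{proof}

\end{document}
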